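\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\HH}{\mathbb H}
\newcommand{\F}{\mathcal F}
\newcommand{\G}{\mathcal G}
\newcommand{\D}{\mathcal D}
\newcommand{\T}{\mathcal T}
\newcommand{\V}{\mathcal V}
\newcommand{\OO}{\mathcal O}
\newcommand{\pa}{\partial}
\newcommand{\opa}{\overline\partial}
\newcommand{\Sing}{\mathrm{Sing}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\im}{\operatorname{Im}}

\title{On compact invariant sets of holomorphic foliations\\ with positive normal bundle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We ask when positivity of the normal bundle of a holomorphic foliation of dimension $n$ and codimension $k$ excludes compact invariant sets disjoint from the singularities. Examples for all $n$ and $k$ show that a nonexistence theorem stated by Brinkschulte for complete intersections is false. We prove nonexistence for $n>k$, for arbitrary compact invariant sets, in compact homogeneous K\"ahler manifolds. This establishes the generalized Brunella conjecture for these manifolds. A restriction on $k$ is necessary: every complex projective space of dimension at least five carries a foliation by curves with an exceptional minimal set.
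\end{abstract}

\section{Introduction}

Let $\F$ be a possibly singular holomorphic foliation of dimension $n$ and codimension $k$ on a complex manifold $X$, with normal bundle $N_\F$. By a \emph{compact invariant set} we mean a nonempty compact union of leaves in $X\setminus\Sing(\F)$. For compact $X$, there is no such set exactly when every leaf accumulates to $\Sing(\F)$. A minimal compact invariant set is \emph{exceptional} if it is neither a leaf nor $X$. Whether exceptional minimal sets occur in $\C\PP^2$ is an open problem of Camacho, Lins Neto and Sad \cite{CLS}; see \cite{CR} for recent progress.

Brunella \cite{Br1} conjectured that there is no compact invariant set if $X$ is compact, $N_\F$ is ample, $k=1$ and $n\ge2$. This was proved for projective spaces by Lins Neto \cite{LN}, for homogeneous manifolds by Brunella \cite{Br2}, and in general by Adachi and Brinkschulte \cite{AB}. Corr\^ea and Fern\'andez-P\'erez \cite{CF} proposed the following extension.

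\medskip\noindent
\textbf{Generalized Brunella conjecture.} \emph{If $X$ is compact, $N_\F$ is ample and $n>k$, then every leaf accumulates to $\Sing(\F)$.}
\medskip

Brinkschulte \cite{B2} raises the question for all $k$. Her main result \cite[Theorem 1.1]{B2} states, for $n\ge2$ and arbitrary $X$ and $k$, that $N_\F$ cannot be Griffiths positive near a compact invariant set of the form
\begin{equation}\label{ci}
M=\{\rho_1=\dots=\rho_k=0\},\qquad \pa\rho_1\wedge\dots\wedge\pa\rho_k\ne0\ \text{ on }M,
\end{equation}
where the $\rho_j$ are smooth real functions. Our first result is that this statement fails in every dimension and codimension.

\begin{theorem}\label{A}
For all $n,k\ge1$ there are a complex manifold $X$ of dimension $n+k$, a nonsingular foliation $\F$ of codimension $k$, and a real-analytic compact invariant set $M$ of the form \eqref{ci} near which $N_\F$ is Griffiths positive.
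\end{theorem}

This also contradicts \cite[Corollary 1.2]{B2} and, for $k=1$, \cite[Theorem 1.1]{B1}. It is compatible with \cite{Br1,AB}, where $X$ is compact K\"ahler. The case $n=k=1$ is the known Levi-flat torus bundle in a hyperbolic Inoue surface (see \cite{ABi}). Our use of number fields follows Sankaran \cite{Sa} and Oeljeklaus--Toma \cite{OT}.

A nonexistence theorem therefore needs a global hypothesis on $X$. Under such a hypothesis we can drop all regularity assumptions on $M$, and weaken Griffiths positivity to ampleness near $M$ (defined in section 2).

\begin{theorem}\label{B}
Let $X$ be a compact connected homogeneous K\"ahler manifold, and let $\F$ be a foliation on $X$ with $n>k$. Then $\F$ has no compact invariant set near which $N_\F$ is ample. In particular, the generalized Brunella conjecture holds for $X$.
\end{theorem}

The closest earlier result for $k\ge2$ is \cite[Theorem 1]{CF}. It shows, for such $X$ with $\lfloor (n+k)/k\rfloor\ge2k+3$ and $\det N_\F$ ample, that $\Sing(\F)$ lies in no absolutely $k$-convex domain.

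On a projective space $N_\F$ is always ample, being a quotient of the tangent bundle. The next theorem thus shows that Brunella's conjecture is false if one allows arbitrary codimension.

\begin{theorem}\label{C}
For every $k\ge4$ there is a foliation by curves on $\C\PP^{k+1}$ which has a real-analytic three-dimensional manifold as a compact invariant set. In particular, it has an exceptional minimal set.
\end{theorem}

Compact laminations have been embedded into projective spaces before \cite{De,FSW}. The additional feature here is that the lamination is tangent to a polynomial vector field without singularities on it. We know of no earlier example of this.

Finally, we give examples in projective manifolds with leaves of any dimension.

\begin{theorem}\label{D}
Let $n\ge1$. In each of the following cases there is a foliation of codimension $k$ on a projective manifold of dimension $n+k$, with a real-analytic compact invariant manifold $M$ near which $N_\F$ is Griffiths positive, and with the stated extra property:
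\begin{enumerate}
\item[(i)] $k\ge n$, and $\F$ is nonsingular;
\item[(ii)] $k\ge n+2$, and $\det N_\F$ is ample on the whole manifold;
\item[(iii)] $k=2n-1$, $M$ is a Levi-flat CR manifold of type $(n,k)$, and $\det N_\F|_M$ is topologically trivial.
\end{enumerate}
\end{theorem}

By (i), $n>k$ is the largest range in which Theorem \ref{B} could extend to all projective manifolds. Part (ii) concerns the variant of the conjecture with $\det N_\F$ ample \cite{CFS}. Part (iii) shows that the more general form of \cite[Theorem 1.1]{B2}, given at the end of the introduction there, fails even for projective $X$. The examples are flat bundles over ball quotients; for related convexity and semipositivity results see \cite{DO,ALS}.

We do not settle the generalized Brunella conjecture for nonhomogeneous $X$. Nor do we decide whether foliations by curves on $\C\PP^2$, $\C\PP^3$ or $\C\PP^4$ can have exceptional minimal sets.

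After the preliminaries, sections 3, 4 and 5 prove Theorems \ref{A}, \ref{B} and \ref{D}. In section 6 we construct a differential operator on a threefold whose values are vector fields along a map to $\C\PP^5$. In section 7 we make these vector fields agree along the double curve of the map. Theorem \ref{C} follows in section 8.

\section{Preliminaries}

A foliation is a saturated involutive subsheaf $T\F\subset TX$. We set $N_\F=TX/T\F$, and $\Sing(\F)$ is the set where this sheaf is not locally free. On the regular part, $N_\F$ is flat along the leaves, and Bott's vanishing theorem \cite{BB} gives
\begin{equation}\label{bott}
c_1(N_\F)^{k+1}=0\quad\text{in }H^{2k+2}(X\setminus\Sing(\F),\C).
\end{equation}

Let $E$ be a holomorphic vector bundle near a compact set $M$, and let $\PP(E)$ be the bundle of lines in $E^*$. We call $E$ \emph{ample near $M$} if $\OO_{\PP(E)}(1)$ has a smooth metric of positive curvature over a neighborhood of $M$. This holds if $E$ is Griffiths positive near $M$, or if $E$ is the restriction of an ample coherent sheaf.

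For a Hermitian metric $h$ on $E$, put $a(v,e)=\langle i\Theta_h(v,v)e,e\rangle$. If $T\subset T^{1,0}X|_M$ is a subbundle, $h$ is \emph{positive along $T$} if $a(v,e)>0$ for all nonzero $v\in T$ and $e\in E|_M$.

\begin{lemma}\label{pos}
(a) If $0\to E'\to E\to E''\to0$ is exact and $E',E''$ have metrics positive along $T$, then so does $E$.

(b) Let $u$ be a smooth real function and $b(v,e)=i\pa\opa u(v,v)|e|^2$. Suppose that on unit vectors $v,e$ over $M$, one of $a,b$ is nonnegative and the other is positive wherever the first vanishes. Then $he^{-Cu}$ is Griffiths positive near $M$ for some $C>0$.
\end{lemma}

\begin{proof}
(a) Choose a smooth splitting and the metric $\varepsilon^2h'\oplus h''$. In unitary frames the second fundamental form is multiplied by $\varepsilon$. Hence the curvature tends uniformly to $\Theta_{h'}\oplus\Theta_{h''}$ as $\varepsilon\to0$.

(b) The new curvature is given by $a+Cb$. By compactness this is positive for large $C$ if $b\ge0$, and for small $C$ if $a\ge0$.
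\end{proof}

We write $\HH$ for the upper half-plane. We shall often use Sard's theorem in the following form. If a finite-dimensional affine space of sections has surjective evaluation onto the fibers of a complex vector bundle of rank $r$, then its general member has no zero on a given real submanifold of dimension less than $2r$.

\section{Complete intersections with positive normal bundle}

\begin{proof}[Proof of Theorem \ref{A}]
Let $K$ be a totally real number field of degree $n+k$, with embeddings $\sigma_1,\dots,\sigma_n,\tau_1,\dots,\tau_k$. By Dirichlet's theorem, the logarithms of the totally positive units form a lattice in the hyperplane $\{\sum\alpha_i+\sum\beta_j=0\}\subset\R^n\times\R^k$.

The $n$-dimensional subspaces of this hyperplane of the form $\beta_j=-\sum_ia_{ji}\alpha_i$, with all $a_{ji}>0$, form an open subset of its Grassmannian. This subset is nonempty (take $a_{ji}=1/k$), so it contains a subspace spanned by lattice vectors. We obtain a group $\mathcal U$ of totally positive units such that $(\log\sigma_i)_i$ maps $\mathcal U$ isomorphically onto a lattice in $\R^n$, and
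\begin{equation}\label{units}
\tau_j(u)\prod_{i=1}^n\sigma_i(u)^{a_{ji}}=1\qquad(u\in\mathcal U,\ 1\le j\le k).
\end{equation}
Let $\Gamma=\OO_K\rtimes\mathcal U$ act on $\HH^n\times\C^k$ by
\[
z_i\mapsto\sigma_i(u)z_i+\sigma_i(b),\qquad w_j\mapsto\tau_j(u)w_j+\tau_j(b).
\]
Put $y_i=\im z_i$. The group $\OO_K$ acts by a lattice of real translations, and $\mathcal U$ acts by a lattice of translations on $(\log y_i)_i$. So the action is free and properly discontinuous. Let $X$ be the quotient, and let $\F$ be induced by $w=\mathrm{const}$.

Set $\phi_j=\prod_iy_i^{a_{ji}}$. By \eqref{units}, the functions $\rho_j=\phi_j\im w_j$ descend to $X$. The map $(\rho_1,\dots,\rho_k)$ is proper, and its fibers are $(n+k)$-torus bundles over an $n$-torus. Its zero set $M=(\HH^n\times\R^k)/\Gamma$ is invariant. On $M$ we have $\pa\rho_j=\phi_j\,dw_j/2i$, so \eqref{ci} holds.

The bundle $N_\F$ is the direct sum of the line bundles spanned by the $\pa/\pa w_j$. By \eqref{units},
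\[
|\pa/\pa w_j|^2=\phi_j^2\exp\Big(-\sum_l\rho_l^2\Big)
\]
defines a metric on the $j$-th summand. At points of $M$ its curvature is
\[
\sum_{l=1}^n\frac{a_{jl}}{2y_l^2}\,i\,dz_l\wedge d\bar z_l+\sum_{l=1}^k\frac{\phi_l^2}2\,i\,dw_l\wedge d\bar w_l>0.
\]
Thus $N_\F$ is a direct sum of positive line bundles near $M$.
\end{proof}

The argument of \cite{B2} breaks down in its Proposition 4.3, which asserts that CR sections of high powers of $\det N_\F$ extend holomorphically to a neighborhood of $M$. Such CR sections are plentiful, as recalled in \cite[section 5]{B2}, but none of the nonzero ones extends here.

\begin{proposition}
In the above example, $(\det N_\F)^\ell$ has no nonzero holomorphic section on $\{|\rho_j|<\varepsilon\text{ for all }j\}$, for any $\ell\ge1$ and $\varepsilon>0$.
\end{proposition}

\begin{proof}
A section is a holomorphic function $f$ on the tube with base $\{y>0,\ |\im w_j|<\varepsilon/\phi_j\}$. This base has convex hull $\R_+^n\times\R^k$, so $f$ extends to $\HH^n\times\C^k$ by Bochner's tube theorem. Being periodic, $f$ has a Fourier expansion
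\[
f=\sum_\mu c_\mu\exp2\pi i\Big(\sum_i\sigma_i(\mu)z_i+\sum_j\tau_j(\mu)w_j\Big),
\]
with $\mu$ in the lattice dual to $\OO_K$. Equivariance gives $c_{u\mu}=\prod_j\tau_j(u)^{-\ell}c_\mu$.

Choose $u\in\mathcal U$ with all $\sigma_i(u)<1$. Then all $\tau_j(u)>1$, so $c_0=0$. If $\mu\ne0$ and $c_\mu\ne0$, take $\im w_j=-\operatorname{sgn}\tau_j(\mu)$. The terms with index $u^m\mu$ are then unbounded as $m\to\infty$, which is impossible.
\end{proof}

\section{Invariant sets in homogeneous manifolds}

In this section $X$ is a compact connected K\"ahler manifold on which a connected complex Lie group $G$ acts transitively. We assume that $M$ is a compact invariant set near which $N_\F$ is ample. The first proposition adapts to laminated sets the method of moving a subvariety by the group, used for Hartshorne's intersection conjecture in \cite{Lu,FL}.

\begin{proposition}\label{meet}
$M$ meets every irreducible analytic subset $Z\subset X$ of dimension at least $k$.
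\end{proposition}

\begin{proof}
The set $Q=\{g\in G\mid gZ\cap M\ne\emptyset\}$ is closed and nonempty. Suppose $Q\ne G$. Then some coordinate ball in $G\setminus Q$ touches $Q$ at a point $g_0$. Replacing $Z$ by $g_0Z$, we may assume $g_0=1$. There is then a smooth function $\chi$ near $1$ with $\chi(1)=0$, $d\chi(1)\ne0$ and $\chi\le0$ on $Q$. Put $\eta=\pa\chi(1)\in\mathfrak g^*\setminus\{0\}$ and $C=Z\cap M$.

Let $p\in C$, and let $\{w=0\}$, with $w=(w_1,\dots,w_k)$, be the plaque through $p$. The complex submanifold $\{g\mid w(gp)=0\}$ through $1$ lies in $Q$. So $\eta$ vanishes on its tangent space, which is the kernel of the surjection $\mathfrak g\to N_{\F,p}$. Viewing $N_\F^*$ as a subbundle of the trivial bundle $\mathfrak g^*$, we find that the constant $\eta$ is a nowhere vanishing section of $N_\F^*$ over $C$.

The point $p$ is not isolated in $Z\cap\{w=0\}$. Otherwise $\dim Z=k$, and the isolated zero of $w|_Z$ persists for $w\circ g|_Z$ with $g$ near $1$. This would make $1$ an interior point of $Q$. Hence $C$ contains a germ of a complex curve through each of its points.

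Measure $\eta$ with the negatively curved metric on $\OO_{\PP(N_\F)}(-1)$. The function $\log\|\eta\|$ is continuous on the compact set $C$. It is subharmonic and nonconstant on the normalization of each of these curves. This contradicts the maximum principle. So $Q=G$, and in particular $1\in Q$.
\end{proof}

\begin{proposition}\label{sing}
If $n>k$, then $\Sing(\F)$ has a component of dimension at least $n-1$.
\end{proposition}

\begin{proof}
Let $L=\det N_\F$. Since $TX$ is globally generated, $L$ has a nonzero section. Average the current of integration over its divisor against a smooth compactly supported probability measure on $G$. This gives a smooth semipositive form $\theta_0$ in $c_1(L)$. By the $\pa\opa$-lemma, it is the Chern form of a metric on $L$.

Near $M$, integrate the $k$-th power of the positive Chern form of $\OO_{\PP(N_\F)}(1)$ along the fibers. The result is a positive $(1,1)$-form $\theta_1$. For a metric induced by a Hermitian metric on $N_\F$, this fiber integral is the Chern form of $L$. Changing the metric on $\OO(1)$ changes it by $i\pa\opa$ of a function. Therefore $\theta_1=\theta_0+i\pa\opa u$ near $M$ for a smooth function $u$.

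At a maximum point of $u|_M$ we get $\theta_0\ge\theta_1>0$ along the leaf. So $\theta_0$ has rank at least $n\ge k+1$ there. Integrating $\theta_0^{k+1}$ against a power of a K\"ahler form shows that $c_1(L)^{k+1}\ne0$.

We conclude as in \cite[Theorem 2]{CF}. If $\dim\Sing(\F)\le n-2$, then
\[
H^{2k+2}(X,X\setminus\Sing(\F);\C)\simeq H_{2n-2}(\Sing(\F),\C)=0.
\]
Restriction to $X\setminus\Sing(\F)$ is then injective in degree $2k+2$, contradicting \eqref{bott}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
Since $n-1\ge k$, the two propositions show that $M$ meets $\Sing(\F)$, which is a contradiction.
\end{proof}

\section{Flat bundles over ball quotients}

Give $V=\C^{r+1}$ a Hermitian form of signature $(r,1)$, and let $\mathbb B\subset\PP(V)$ be the ball of negative lines. Here the projective space of a vector space consists of its lines. Choose a torsion-free cocompact lattice $\Gamma\subset SU(r,1)$, which exists by \cite{Bo}, and put $B=\mathbb B/\Gamma$.

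The tautological line bundle descends to a line bundle $\Lambda$ on $B$ with curvature $\omega=-i\pa\opa\log(1-|z|^2)>0$. Since $\omega$ has negative bisectional curvature, $T^*B$ is Griffiths positive.

Let $Y$ be a Fano manifold on which $SU(r,1)$ acts, and set $X=(\mathbb B\times Y)/\Gamma$. Then $X$ is projective, because $K_{X/B}^{-1}$ is ample on the fibers of $X\to B$. The sets $\mathbb B\times\{y\}$ define a nonsingular foliation $\G$ with $N_\G=T_{X/B}$. Equivariant bundles on $Y$ descend to bundles on $X$ which are flat along $\G$. We omit pullbacks from the notation.

\begin{proof}[Proof of Theorem \ref{D}]
(i) For $j\ge0$, let $Y$ be the blow-up of $\PP(V^*\oplus\C^j)$ along $\PP(\C^j)$, with $Y=\PP(V^*)$ if $j=0$. This is a Fano manifold fibered over $\PP(V^*)$. The complement of the exceptional divisor is the total space of $\OO(1)^{\oplus j}$.

Let $\xi$ be the line bundle on $X$ induced by $\OO_{\PP(V^*)}(1)$. The pairing of $V^*$ with $V$ gives a section $\ell=w_0+\sum w_iz_i$ of $\xi\otimes\Lambda^{-1}$. Let $X^\circ$ be the complement of $\{\ell=0\}$ and of the exceptional divisor. The hyperplanes not containing $z$ form an affine space modelled on $\Hom(V/\Lambda_z,\Lambda_z)=T_z^*\mathbb B$. Thus on $X^\circ$ we have $\xi\simeq\Lambda$ and an exact sequence
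\[
0\to\Lambda^{\oplus j}\to N_\G\to T^*B\to0.
\]
The bundle $X^\circ\to B$ has Stein fibers. A partition of unity on $B$ therefore gives a function $u$ which is strictly plurisubharmonic on the fibers. By Lemma \ref{pos}(b), the pullback of any Griffiths positive bundle on $B$ is Griffiths positive near each compact subset of $X^\circ$. By Lemma \ref{pos}(a), so is $N_\G$.

The hyperplanes tangent to $\pa\mathbb B$ form an invariant sphere $\mathbb S\subset\PP(V^*)$, which we place in the zero section of $\OO(1)^{\oplus j}$. They do not meet $\mathbb B$. So $M_0=(\mathbb B\times\mathbb S)/\Gamma$ is a compact $\G$-invariant manifold in $X^\circ$. Take $r=n$, $j=k-n$ and $\F=\G$.

\smallskip
(ii) Take instead $r=n+1$ and $j=k-n-2$. For large $m$, choose $f\in H^0(B,\Lambda^m)$ with smooth zero divisor. Then $f\ell^m$ is a section of $\xi^m$, so it can be differentiated along $\G$:
\[
d_z(f\ell^m)=\ell^{m-1}\vartheta,\qquad
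\vartheta=\ell\,d_zf+mf\,d_z\ell\in H^0(X,T^*\G\otimes\xi\otimes\Lambda^{m-1}).
\]
The kernel of $\vartheta$ in $T\G$ is a foliation $\F$ of dimension $n$ and codimension $k$.

On $\{\ell=0\}$ the form $\vartheta$ vanishes only where $f=0$. Off this divisor, $\vartheta=0$ forces $f\ne0$ and $d_z\log\ell=-m^{-1}d_z\log f$, which determines $[w]$ in terms of $z$. Hence $\vartheta$ vanishes in codimension at least two, and
\[
\det N_\F=K_{X/B}^{-1}\otimes\xi\otimes\Lambda^{m-1}.
\]
This is ample for large $m$.

The manifold $M=M_0\cap\{f=0\}$ is $\F$-invariant, and $\vartheta\ne0$ on it. Near $M$ there is an exact sequence $0\to\Lambda^m\to N_\F\to N_\G\to0$. So $N_\F$ is Griffiths positive near $M$, as in (i).

\smallskip
(iii) Take $r=n$ and $\F=\G$. Let $Y$ be the manifold of flags $p\subset P\subset V$, where $p$ is a line and $P$ a hyperplane. It has dimension $2n-1$. The antiholomorphic involution $(p,P)\mapsto(P^\perp,p^\perp)$ has as fixed set the sphere $\mathbb S=\{(p,p^\perp)\mid p\text{ null}\}$. So $M=(\mathbb B\times\mathbb S)/\Gamma$ is Levi-flat of type $(n,2n-1)$. The bundle $N_\F|_M$ is the complexification of a real bundle, which is orientable because $SU(n,1)$ is connected. Hence its determinant is topologically trivial.

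The bundle $TY$ has an equivariant filtration with quotients
\[
\Hom(p,P/p),\qquad\Hom(P/p,V/P),\qquad\Hom(p,V/P).
\]
Over $\mathbb S$, the Hermitian form is positive definite on $P/p$ and identifies $V/P$ with $\bar p^{\,*}$. Over $\mathbb B\times\mathbb S$, give $p$ the invariant metric $|\zeta|^2=|\langle\tilde z,\zeta\rangle|^2/|\langle\tilde z,\tilde z\rangle|$, where $\tilde z\in V$ lifts $z$. Its curvature along the leaves is $-\omega$. The three quotients therefore have leafwise curvatures $\omega\otimes\mathrm{Id}$, $\omega\otimes\mathrm{Id}$ and $2\omega$.

Extend these metrics to a neighborhood of $M$. By Lemma \ref{pos}(a), $N_\F$ has a metric positive along $T\F|_M$. As in \cite{Br1}, we now use $u=\mathrm{dist}(\cdot,M)^2$. Its Levi form on $M$ is semipositive with kernel $T\F$, so Lemma \ref{pos}(b) applies.
\end{proof}

\section{A differential operator on a ruled threefold}

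Let $\Gamma\subset PSL_2(\R)$ be a torsion-free cocompact lattice, and set $B=\HH/\Gamma$. We start from the ruled surface $S=(\HH\times\PP^1)/\Gamma$ (cf.\ \cite{DO}), where $\Gamma$ acts diagonally on the coordinates $(z,w)$. The section $\Delta=\{z=w\}$ has self-intersection $-\deg K_B$. Put $L_{a,b}=K_B^a\otimes\OO(b\Delta)$. By the ampleness criterion for ruled surfaces, $L_{2,1}$ is ample.

Consider the following variant of the Maass--Shimura operator:
\[
\nabla:L_{a,b}\to L_{a+1,b+1},\qquad
\nabla(f\,dz^a)=\Big(\pa_zf+\frac{2a}{z-w}f\Big)dz^{a+1}.
\]
To see that it is well defined, let $\mathbf e=dz/(z-w)^2$. Then $\gamma^*\mathbf e=\mathbf e/\gamma'(w)$ for $\gamma\in PSL_2(\R)$, and the factor does not depend on $z$. Moreover
\[
\nabla(f\mathbf e^a)=\kappa\,(\pa_zf)\,\mathbf e^{a+1},\qquad\kappa=(z-w)^2.
\]
All local formulas below refer to the frames $\mathbf e^a$ on $S\setminus\Delta$. Points with $w=\infty$ are treated by a M\"obius change of coordinates.

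Fix a power $A$ of $L_{2,1}$ whose sections take arbitrary $1$-jets at any three distinct points of $S$. On $W=S\times\PP^1$ define
\[
H=A\boxtimes\OO(1),\qquad
E_d=H^d\otimes\big((A^{-1}\otimes L_{-1,-1})\boxtimes\OO(1)\big)\quad(d\ge0).
\]
The bundle $H$ is very ample, and $E_d$ has degree $d+1$ on the lines $\{y\}\times\PP^1$. Put $\Delta_W=\Delta\times\PP^1$ and $R=\{w\in\R\cup\{\infty\}\}\subset W$. Then $R$ is a compact real-analytic hypersurface disjoint from $\Delta_W$.

Let $[t_0:t_1]$ be coordinates on the last factor of $W$, and write $\pa_j=\pa/\pa t_j$. For a local section $s$ of $E_d$ and a global section $x$ of $H$, define a bracket of Rankin--Cohen type:
\[
\{s,x\}=\pa_0s\,\nabla\pa_1x-\pa_1s\,\nabla\pa_0x
+\frac1{d+1}\big(\pa_1x\,\nabla\pa_0s-\pa_0x\,\nabla\pa_1s\big).
\]
This is a holomorphic section of $H^d$, also along $\Delta_W$. In the chart $t_0=1$, $t_1=t$, Euler's identity gives $\pa_0s=(d+1)s-ts_t$ and $\pa_0x=x-tx_t$. Therefore
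\begin{equation}\label{bracket}
\{s,x\}=\kappa\Big(s_zx_t-s_tx_z+(d+1)s\,x_{zt}-\frac{s_{zt}}{d+1}\,x\Big).
\end{equation}

Now let $x=(x^0,\dots,x^5)$ be sections of $H$ without common zeros. They define a finite map $\iota:W\to\PP^5$. Write $T=T\PP^5$. The Euler sequence maps the tuple $(\{s,x^i\})_i$ to a section $\D s$ of $\iota^*T\otimes H^{d-1}$. The last term of \eqref{bracket} is killed by this map, and we get
\begin{equation}\label{op}
\D s=\kappa\big(s_z\iota_t-s_t\iota_z+(d+1)s\,\nu\big)\quad\text{on }W\setminus\Delta_W.
\end{equation}
Here $\iota_z,\iota_t$ are the partial derivatives of $\iota$, and $\nu$ is the image of $x_{zt}$. The spaces
\[
\T=\langle\iota_z,\iota_t\rangle\subset\V=\langle\iota_z,\iota_t,\nu\rangle\subset\iota^*T
\]
do not depend on the chart.

For functions $f_1,f_2$, the identity
\[
\D(f_1f_2s)=f_1\D(f_2s)+f_2\D(f_1s)-f_1f_2\D s
\]
follows from \eqref{op} and extends to $\Delta_W$ by continuity. Hence, for every ideal sheaf $\mathcal J$,
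\begin{equation}\label{ideal}
\D(\mathcal J^2E_d)\subset\mathcal J\cdot\iota^*T\otimes H^{d-1}.
\end{equation}

On $\{s=0\}$, the field $\D s$ is tangent to the curves $\{s=0,\ w=\mathrm{const}\}$. Our aim is to choose $s$ so that $\D s$ comes from a polynomial vector field. For an embedding of $W$ into $\PP^7$, this would hold for all $s$ of large degree, by Serre's vanishing theorem. In $\PP^5$ we have to take care of a double curve.

\section{Vector fields along the double curve}

Call $p\in W$ \emph{simple} if $\iota^{-1}(\iota(p))=\{p\}$ and $d\iota_p$ is injective. Call $p$ \emph{double} if its fiber consists of two distinct points $p,p'\notin\Delta_W$ such that
\begin{equation}\label{double}
\T_p+d\iota(T_{p'}W)=\T_p+\V_{p'}=T_{\iota(p)}\PP^5,
\end{equation}
and such that the same holds with $p$ and $p'$ exchanged. For dimension reasons these sums are direct. Let $\Sigma$ be the algebraic set of nonsimple points, and let $\Sigma_0\subset\Sigma$ consist of those which are not double. Both sets are unions of fibers of $\iota$.

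\begin{lemma}\label{generic}
We can choose $x$ so that $\Sigma_0$ is finite and disjoint from $R$.
\end{lemma}

\begin{proof}
Write $x=x_0t_0+x_1t_1$ with $x_0,x_1\in H^0(S,A)^6$. Linear dependence of $x_0$ and $x_1$ at a given point of $S$ is a condition of codimension $5$. So we may assume that it occurs nowhere. Then $\iota$ is defined everywhere, and distinct points of a fiber of $\iota$ lie over distinct points of $S$.

At up to three such points, the vectors $x,x_z,x_w,x_t$ can be prescribed independently, by the choice of $A$. The same holds for $x_{zt}$ at points off $\Delta_W$. Fix $p\notin\Delta_W$. If $p\in\Sigma_0$, then one of the following occurs; we indicate the codimension of the corresponding set of tuples $x$.
\begin{itemize}
\item $d\iota_p$ is not injective: codimension $3$.
\item The fiber of $p$ has two further points: codimension at least $10-6=4$.
\item The fiber has a further point in $\Delta_W$: codimension at least $5-2=3$.
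\item The fiber has a further point $p'\notin\Delta_W$, and one of the four determinants expressing \eqref{double} and its symmetric version vanishes: codimension at least $5+1-3=3$.
\end{itemize}
For fixed $p\in\Delta_W$, the condition $p\in\Sigma$ has codimension at least $5-3=2$. Since $\dim W=3$ and $\dim\Delta_W=2$, the set $\Sigma_0$ is finite for general $x$.

Finally, $\dim_\R R=5<6$. So the pairs $(x,p)$ with $p\in\Sigma_0\cap R$ form a semianalytic set of smaller real dimension than the space of tuples. Its projection to that space has measure zero.
\end{proof}

Fix such an $x$. Near the image of a double point, $\iota(W)$ consists of two smooth branches meeting transversally along a smooth curve. By \eqref{double}, this curve is not tangent to $\T_p$. Hence $w$ is a local coordinate on $\Sigma$ near $p$. In particular, $\Sigma\cap R$ is a compact real curve, possibly empty. It also follows from \eqref{double} that $\lambda=\V_p\cap\V_{p'}$ is a line, and that
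\[
\V_p=\T_p\oplus\lambda.
\]

\begin{proposition}\label{match}
For infinitely many $d$ there are $s\in H^0(W,E_d)$ and $v\in H^0(\PP^5,T(d-1))$ such that $\D s=\iota^*v$ and $s$ has no zero on $\Sigma\cap R$.
\end{proposition}

\begin{proof}
By Sard's theorem, there is a homogeneous polynomial $g$ of some degree $l\ge1$ which vanishes on $\iota(\Sigma_0)$ and nowhere on $\iota(\Sigma\cap R)$. The varieties
\[
P^\circ=\PP^5\setminus\{g=0\},\qquad W^\circ=\iota^{-1}(P^\circ),\qquad\Sigma^\circ=\Sigma\cap W^\circ
\]
are affine, and $\Sigma^\circ$ consists of double points. In this proof all sections are algebraic.

The lines $\lambda$ form a line bundle on $\iota(\Sigma^\circ)$. Using Sard's theorem again, choose a section $u$ of $\lambda(-1)$ without zeros on $\iota(\Sigma\cap R)$. We denote its pullback to $\Sigma^\circ$ by the same letter.

Let $\mathcal I$ be the ideal of $\Sigma^\circ$ in $W^\circ$. By \eqref{op} with $d=0$, restricting $\D$ to $\Sigma^\circ$ gives two $\OO$-linear maps
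\[
E_0\to(\V/\T)\otimes H^{-1},\qquad \mathcal IE_0\to\T\otimes H^{-1}.
\]
The first sends $s$ to $\kappa s\nu$, so it is surjective. The second is surjective because $w$ is a coordinate on $\Sigma^\circ$, so that $s_z$ and $s_t$ can be prescribed along $\Sigma^\circ$. As $W^\circ$ is affine, both maps are surjective on global sections.

Using first one map and then the other, we find $\sigma\in H^0(W^\circ,E_0)$ with $\D\sigma=u$ on $\Sigma^\circ$. Since $\kappa\sigma\nu\equiv u$ modulo $\T$, the section $\sigma$ has no zero on $\Sigma\cap R$.

Regard $g$ as a section of $H^l$. For sections $s$ of $E_0$ on $W^\circ$, put $\Psi s=g^{-1}\D(gs)-\D s$. By \eqref{op},
\[
\Psi s=\kappa s\Big(\frac{g_z}g\,\iota_t-\frac{g_t}g\,\iota_z+l\nu\Big),\qquad
\D(g^ms)=g^m(\D s+m\Psi s).
\]
On $\Sigma^\circ$ we have $\Psi\sigma\equiv lu$ modulo $\T$. So there is $\tau\in H^0(W^\circ,\mathcal IE_0)$ with $\D\tau=lu-\Psi\sigma$ on $\Sigma^\circ$. Set $s_m=g^m(\sigma+m\tau)$. Then
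\[
\D s_m=g^m\big(\D\sigma+m(\Psi\sigma+\D\tau)+m^2\Psi\tau\big).
\]
The three coefficients in the parentheses do not depend on $m$. On $\Sigma^\circ$ they restrict to $u$, $lu$ and $0$. Each of them thus takes the same value at $p$ and $p'$.

Since the two branches are transversal, each coefficient descends to $\iota(W^\circ)$. It then extends to the affine variety $P^\circ$. We obtain sections $v_0,v_1,v_2$ of $T(-1)$ on $P^\circ$.

For all large $m$, the sections $g^m\sigma$ and $g^m\tau$ extend to $W$, and the sections $g^mv_i$ extend to $\PP^5$. Take
\[
d=ml,\qquad s=s_m,\qquad v=g^m(v_0+mv_1+m^2v_2).
\]
On $\Sigma\cap R$ we have $s=g^m\sigma\ne0$.
\end{proof}

\section{Proof of Theorem \ref{C}}

Let $\mathfrak c\subset\OO_W$ be the conductor of $W\to\iota(W)$. Its zero set is $\Sigma$, and $\iota_*\mathfrak c\subset\OO_{\iota(W)}$. By Serre's theorems, the following hold for all large $d$:
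\begin{enumerate}
\item[(a)] every section of $T(d-1)$ on $\iota(W)$ extends to $\PP^5$;
\item[(b)] the sections of $\mathfrak c^2E_d$ take arbitrary $1$-jets at each point of $W\setminus\Sigma$.
\end{enumerate}
Choose such a $d$ for which Proposition \ref{match} provides a section $s^*$. Consider the sections
\[
s=s^*+s',\qquad s'\in H^0(W,\mathfrak c^2E_d).
\]
By \eqref{ideal} and (a), each of them satisfies $\D s=\iota^*v$ for some $v\in H^0(\PP^5,T(d-1))$. None of them vanishes anywhere on $\Sigma\cap R$. By (b) and Sard's theorem, we can choose $s'$ so that
\begin{equation}\label{trans}
(s,s_z,s_t)\ne(0,0,0)\quad\text{on }R,
\end{equation}
because this excludes three complex equations on a real five-dimensional manifold.

Set $M=R\cap\{s=0\}$. This set is compact. It is nonempty, since $E_d$ has positive degree on the lines $\{y\}\times\PP^1$. By \eqref{trans}, it is a real-analytic three-dimensional manifold, foliated by the smooth complex curves $\{s=0,\ w=c\}$ with $c\in\R\cup\{\infty\}$. All its points are simple, so $\iota$ embeds it into $\PP^5$.

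On $M$, formula \eqref{op} becomes
\[
\iota^*v=\kappa\,d\iota\big(s_z\pa_t-s_t\pa_z\big).
\]
This vector is nonzero and tangent to the images of the above curves. Thus $\iota(M)$ is a compact invariant set of the foliation defined by $v$. This proves the first assertion for $k=4$.

For $k>4$, represent $v$ by a homogeneous polynomial vector field on $\C^6$, and regard it as a vector field on $\C^{k+2}$ which does not involve the additional variables. The resulting foliation on $\PP^{k+1}$ still has $\iota(M)\subset\PP^5$ as a compact invariant set.

By Zorn's lemma, $\iota(M)$ contains a minimal compact invariant set. This set is not a compact leaf, since $\det N_\F$ is ample and flat along the leaves. It is therefore exceptional. \hfill$\square$

\end{document}
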